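\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Otild}{\tilde{O}}
\floatname{algorithm}{Procedure}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{Almost Optimal Distance Oracles\\ for Planar Graphs with Failing Edges}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that exact distance oracles for undirected planar graphs can tolerate any constant number of edge failures at only a subpolynomial cost in space and query time.
For an $n$-vertex weighted undirected planar graph $G$ and any constant $k$, we give a data structure of size $n^{1+o(1)}$ that, given two vertices and a set $F$ of at most $k$ edges, returns their exact distance in $G-F$ in $n^{o(1)}$ time.
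With size $n^{1+\varepsilon}$, the query time is polylogarithmic.
Even for a single failure, earlier oracles needed essentially quadratic space for such query times, and about $\sqrt n$ query time in almost linear space [SODA 2012, SODA 2019, STOC 2024].
\end{abstract}

\section{Introduction}

A distance oracle describes one fixed graph, but in a road or communication network a few links are usually out of service.
A \emph{fault-tolerant} distance oracle receives two vertices $s,t$ and a set $F$ of at most $k$ failed edges, and returns the distance from $s$ to $t$ in $G-F$.
The best one could ask for is linear space and constant query time for every fixed $k$.

For planar graphs without failures, this goal has been reached up to subpolynomial factors~\cite{CGMW19,LP21,JACM23}, and Mozes and Prigan~\cite{MP26} recently showed how to build such oracles in almost linear time.
With failures, a polynomial gap has remained.
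To the best of our knowledge, every known oracle with subpolynomial query time uses $n^{2-o(1)}$ space, already for one failed edge in an undirected planar graph.
We close this gap in undirected graphs, for every constant number of edge failures.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected planar graph with $n$ vertices and nonnegative edge weights, and let $k$ be a constant.
There is a data structure of size $n^{1+o(1)}$ that, given vertices $s,t$ and a set $F$ of at most $k$ edges, returns the exact distance from $s$ to $t$ in $G-F$ in $n^{o(1)}$ time.

More generally, for all integers $k\ge1$ and $1\le m\le\log n$, there is such a data structure with size $n^{1+1/m}(\log n)^{O(k)}$ and worst-case query time $(k\log n)^{O(k^2m)}$.
\end{theorem}

For constant $k$ and $m$, this is space $n^{1+\varepsilon}$ and polylogarithmic query time.
If $k=o(\sqrt{\log n/\log\log n})$, then $m=\lceil \sqrt{\log n/\log\log n}/k\rceil$ makes both the space per vertex and the query time $2^{O(k\sqrt{\log n\log\log n})}=n^{o(1)}$.
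The theorem also holds on orientable surfaces of any fixed genus (Theorem~\ref{thm:genus}).

The oracle can be built in $n^{2+1/m}(\log n)^{O(k)}$ time by a randomized algorithm whose output, with high probability, answers all queries correctly.
It can be built deterministically with an additional factor of $n$.
We do not match the almost linear construction time of~\cite{MP26}.
We also do not handle directed graphs, and a failed vertex counts as many failures as it has edges.

\paragraph{History of Fault-Tolerant Distance Oracles for Planar Graphs}
Baswana, Lath and Mehta~\cite{BLM12} treated a single failure in SODA 2012.
For a fixed source they obtained near-linear space and logarithmic query time.
For all pairs they obtained space $\Otild(n^2/Q)$ and query time $\Otild(Q)$, for any $Q\in[1,\sqrt n]$.

In SODA 2019, Charalampopoulos, Mozes and Tebeka gave oracles for several failures.
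For constant $k$, the journal version of their work~\cite{CMT22} has space $n^{k+1+o(1)}/Q^{2k}$ and query time $\Otild(Q)$.
At one end of this tradeoff, the query runs the algorithm of Fakcharoenphol and Rao~\cite{FR06} in $\Otild(\sqrt n)$ time.
At the other end, the space is that of a separate oracle for every failure set.
Both works allow directed graphs and vertex failures.

For fast queries, the best space bounds did not use planarity at all.
In general graphs, $\Otild(n^2)$ space suffices for one or two failures~\cite{DTCR08,DP09}.
For $k$ failed edges in undirected graphs, Duan and Ren~\cite{DR22} gave an oracle of size $O(kn^4)$ with query time $k^{O(k)}$.
In STOC 2024, Dey and Gupta~\cite{DG24} obtained size $O(k^4n^2\log^2(nW))$ and query time $(k\log(nW))^{O(k^2)}$, for integer weights up to $W$.

\paragraph{Additional related work}
Near-linear space with polylogarithmic query time was known in planar graphs for easier queries.
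These include reachability under one failure~\cite{IKP21} and $(1+\varepsilon)$-approximate distances, under several failures in undirected graphs~\cite{ACG12} and under one failure in directed graphs~\cite{BCG25}.
A dynamic oracle can simulate failures by updates.
However, the dynamic oracle of~\cite{FR06} spends $\Otild(n^{2/3})$ time per operation, and the offline one of~\cite{DPW22} spends $\Otild(\sqrt n)$.

\paragraph{Voronoi Diagrams}
Following Cabello~\cite{Cab19} and Cohen-Addad, Dahlgaard and Wulff-Nilsen~\cite{CDW17}, the failure-free oracles are based on Voronoi diagrams.
Take the shortest path tree of a vertex $q$, mark a set $M$ of separator vertices, and color every vertex by its nearest marked ancestor.
The color classes are the Voronoi cells.
They can be represented in $\Otild(|M|)$ space so that the color of a given vertex $t$ can be found quickly~\cite{GMWW18,CGMW19}.
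That color is a vertex further along the shortest path from $q$ to $t$, and the query continues from there.

Failures destroy this picture.
A single failed edge can change many cells, and there is no room to store a diagram for each failure, since $|M|$ may be far smaller than $n$.

\subsection{Our Results and Techniques}

A shortest path in $G-F$ follows the shortest path tree $T$ of its source up to some vertex $y$, and then leaves it.
Our main technical result, Theorem~\ref{thm:core}, is a structure of size $|M|(\log n)^{O(k)}$ that returns a short list of colors containing the color of $y$.
It does so for every $t$ and $F$, although $y$ itself is unknown.
As in~\cite{DR22,DG24}, such lists of vertices are then combined with the restoration theorem of Afek et al.~\cite{ABK02} to recover the entire path.

The structure is built on the cotree of $T$.
Mozes and Prigan~\cite{MP26} related this cotree to the dual Voronoi diagram, and searched along its fundamental cycles to construct diagrams.
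We use the same cycles at query time.
The edge by which the path leaves $T$ lies on the cotree path between the two sides of a failed edge.
We cover the relevant part of the cotree by a few precomputed subpaths, called \emph{channels}, and a few leftover parts with constantly many colors each.
For every channel we store a new Voronoi diagram, for the paths that are forced to cross that channel.
It has only the colors seen along the channel, so all the new diagrams together are just $O(\log n)$ times larger than the old one.

The paths in a new diagram may again run into $F$, so we recurse.
The central point is that the recursion has depth at most $2k$.
A channel leads into a subtree that hangs from an endpoint $b$ of a failed edge.
In an undirected graph one can climb this subtree to $b$ without meeting $F$.
This observation is classical for one failure~\cite{MMG89,HS01}.
We turn it into a potential argument: once that channel is crossed, no later diagram underestimates the distance to $b$, and therefore $b$ never causes another recursive call.

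We must also locate vertices in the new diagrams, whose sites are long dual paths and whose distances we cannot evaluate.
Long and Pettie~\cite{LP21} showed that tests against cycles made of shortest paths can replace most distance computations in point location.
We give a structure of size $\Otild(n)$ that supports such a test for \emph{any} stored cycle made of few shortest paths.
This yields point location, up to three candidate colors, in any tree whose root paths consist of few shortest paths.

Point location is presented in Section~\ref{sec:location}, the nested diagrams in Section~\ref{sec:core}, and the oracle in Section~\ref{sec:oracle}.

\paragraph{Application to arbitrary changes}
With the same bounds, a query may specify $k$ arbitrary deletions, weight changes and insertions, even insertions that destroy planarity.
Let $F$ consist of the deleted and reweighted edges.
Compute the distances in $G-F$ among $s$, $t$ and the endpoints of all changed edges, using $O(k^2)$ queries.
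Then add the reweighted and inserted edges to this small complete graph and run Dijkstra's algorithm.

\section{Preliminaries}

The input is a simple undirected plane graph $G=(V,E)$ with weights $w$.
Space is measured in words, each holding a distance or an $O(\log n)$-bit integer.
The notation $\Otild(\cdot)$ hides factors polylogarithmic in $n$.

We assume that $G$ is connected, has bounded degree, and has only triangular faces.
To ensure this, connect the components by auxiliary edges, replace each vertex of degree more than three by a path of zero-weight edges, and triangulate each face by auxiliary edges in a zigzag pattern.
The result has $O(n)$ vertices and degree at most nine.
Loops and parallel edges created by the triangulation do no harm.
Auxiliary edges get a weight larger than the sum of all original weights, and an answer at least this large is reported as $\infty$.

We also assume that weights are positive and that shortest paths in $G-F$ are unique whenever $|F|\le k$.
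For this, give every edge a positive secondary weight and compare lexicographically.
Secondary weight $2^i$ on the $i$th edge always works, and slows the construction by a factor of $O(n)$.
Independent random integers of $O(k\log n)$ bits work with high probability, by the isolation lemma~\cite{MVV87} and a union bound over all $(s,t,F)$.
The oracle does not store secondary weights, because a query just takes the minimum length over some walks in $G-F$ that include the shortest one.

We write $\pi(u,v)$ and $d(u,v)$ for the shortest path and the distance in $G$, and $\pi_F(u,v)$ and $d_F(u,v)$ for those in $G-F$.
For a path or a tree $T$, the path in $T$ from $u$ to $v$ is denoted by $T[u,v]$.
A vertex is its own ancestor and descendant.

\paragraph{Replacement paths.}
The \emph{divergence vertex} of $\pi_F(q,t)$ is its last vertex $y$ such that $\pi(q,y)$ avoids $F$.
By uniqueness, $\pi(q,y)$ is a prefix of $\pi_F(q,t)$.

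\begin{theorem}[Afek et al.~\cite{ABK02}]\label{thm:restoration}
In an undirected graph with positive weights, if $|F|\le k$ then $\pi_F(s,t)$ is a concatenation of at most $k+1$ shortest paths of $G$ and at most $k$ edges.
\end{theorem}

\paragraph{Cotrees and channels.}
Let $T$ be a spanning tree of $G$.
The duals of the other edges form a spanning tree $T^*$ of the dual graph, called the \emph{cotree}.
Gluing the faces of $G$ along the non-tree edges only, we obtain a triangulated polygon with no interior vertices.
Its sides are copies of the edges of $T$, and its \emph{diagonals} are the non-tree edges.
A vertex of $G$ may appear as several corners of the polygon.
Each diagonal $c$ separates the faces into two sets, which are the two sides of the fundamental cycle of $c$ with respect to $T$.

A \emph{channel} is the sequence of diagonals along a path of $T^*$ with at least two edges.
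Its \emph{body} is the part of the polygon between its first and last diagonals.
The body is bounded by these two diagonals and by two walks in $T$, called the \emph{banks}.
Every diagonal of the channel joins the two banks.
To \emph{orient} a channel, we choose a bank and direct all its diagonals away from that bank.

\paragraph{Separators and recursive decompositions.}
For $R\subseteq V$, let $\partial R$ be the set of vertices of $R$ that have a neighbor outside $R$.
We use a decomposition into connected vertex sets, which follows from the separator theorem by standard arguments.

\begin{lemma}\label{lem:decomposition}
One can compute in $\Otild(n)$ time a binary tree of height $O(\log n)$ whose nodes, called \emph{pieces}, are vertex sets that induce connected subgraphs.
The root is $V$, the leaves are singletons, the two children of a piece partition it, and $\sum_R|\partial R|^2=\Otild(n)$.
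\end{lemma}

\begin{proof}
We show how to split a piece $R$.
Since degrees are bounded, any connected set $C$ with $|C|\ge2$ can be broken into components of size at most $2|C|/3$ by deleting $O(\sqrt{|C|})$ edges~\cite{LT79}.
Apply this recursively to $R$, and call $R$ and all the components that arise \emph{clusters}.
Working bottom-up, build a spanning tree of $R$ in which every cluster induces a subtree.
This tree has bounded degree, so some edge $e$ splits it into two parts that each contain a constant fraction of $R$.
These parts are the children of $R$.

An edge joining the two parts was deleted from a cluster that contains both its endpoints.
That cluster contains the tree path between them, and hence contains $e$.
The clusters containing $e$ have geometrically decreasing sizes, so $O(\sqrt{|R|})$ edges join the children of $R$.

For a proper ancestor $A$ of $R$, let $\beta_A(R)$ count the vertices of $R$ incident to an edge joining the children of $A$.
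By Cauchy--Schwarz, $|\partial R|^2=O(\log n)\sum_A\beta_A(R)^2$.
For a fixed $A$, the values $\beta_A(R)$ over the pieces $R$ of any one depth sum to $O(\sqrt{|A|})$, so their squares sum to $O(|A|)$.
Hence $\sum_R|\partial R|^2=O(\log^2n)\sum_A|A|=O(n\log^3n)$.
\end{proof}

For an integer $1\le\delta\le\lceil\log n\rceil$, the \emph{$\delta$-decomposition} keeps only the leaves and the pieces whose depth is divisible by $\delta$.
For an internal piece $R$ of the $\delta$-decomposition, let $X_\delta(R)$ be the union of $\partial C$ over its at most $2^\delta$ children $C$ there.
Then $\partial R\subseteq X_\delta(R)\subseteq R$ and, by Cauchy--Schwarz,
\begin{equation}\label{eq:pairs}
\sum_R|X_\delta(R)|^2=\Otild(2^\delta n).
\end{equation}

\begin{lemma}\label{lem:waypoints}
Let $P$ be a path from $u$ to $v$.
There are vertices $u=x_0,x_1,\dots,x_p=v$ and internal pieces $R_1,\dots,R_p$ of the $\delta$-decomposition, with $p=O(\log n/\delta)$, such that $x_{i-1}\in X_\delta(R_i)$ and $x_i$ is the last vertex of $P$ in $X_\delta(R_i)$.
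\end{lemma}

\begin{proof}
Assume $u\ne v$.
Let $R_1,\dots,R_p$ be the internal pieces on the path from the leaf $\{u\}$ to the leaf $\{v\}$ in the $\delta$-decomposition.
We have $u\in\partial\{u\}\subseteq X_\delta(R_1)$.
Suppose that $x_{i-1}\in X_\delta(R_i)$, so that $x_i$ is defined.

If $v\notin R_i$, then the last vertex of $P$ in $R_i$ belongs to $\partial R_i$.
It is therefore $x_i$, and it belongs to $X_\delta(R_{i+1})$ because $R_{i+1}$ is the parent of $R_i$.

Otherwise, let $C$ be the child of $R_i$ that contains $v$.
If $x_i$ were outside $C$, then $P$ would later enter $C$ through $\partial C\subseteq X_\delta(R_i)$, a contradiction.
So $x_i\in\partial C$.
Either $C=R_{i+1}$ and $x_i\in X_\delta(R_{i+1})$, or $C=\{v\}$ and $x_i=v$.
\end{proof}

\section{Point Location Without Distance Queries}\label{sec:location}

A \emph{marked tree} $(T,M)$ is a rooted spanning tree $T$ of $G$ with a set $M$ of marked vertices that includes the root.
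The \emph{color} of a vertex is its nearest marked ancestor.
The tree has \emph{order} $h$ if every path from the root is a concatenation of at most $h$ subpaths, each a shortest path of $G$ or a single edge.

\begin{theorem}\label{thm:cover}
Given a global structure of size $\Otild(n)$, any marked tree $(T,M)$ of order $h$ has a representation of size $O(h|M|\log n)$ with the following properties.
It specifies a family of \emph{standard channels}.
The number of distinct colors among the endpoints of the diagonals of a channel, summed over all standard channels, is $O(|M|\log n)$.

Given a set $Y$ of vertices, a procedure \textsc{Cover}$(Y)$ returns $O(|Y|\log^2n)$ colors and standard channels in $\Otild(h|Y|)$ time, such that:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item The color of every vertex of $Y$ is returned.
\item No vertex of $Y$ is a corner of the body of a returned channel.
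\item If a diagonal separates two faces incident to vertices of $Y$, then either it belongs to a returned channel or the colors of both its endpoints are returned.
\end{enumerate}
\end{theorem}

We first describe the global structure, and then the representation.

\subsection{Deciding the Side of a Cycle}

For a piece $R$, let $E(R)$ be the set of edges with an endpoint in $R$, and fix a face $f_R$ incident to a vertex of $R$.
Since $R$ is connected, any two faces incident to $R$ are joined by a dual path that crosses only edges of $E(R)$.
For each child $C$ of $R$, let $\gamma_C\subseteq E(R)$ be the set of edges crossed by such a path from $f_C$ to $f_R$.
Let $\Gamma_C$ be the symmetric difference of the sets $\gamma_{C'}$ over all non-root ancestors $C'$ of $C$, including $C$.

For each face $f$, fix an incident vertex $v_f$.
Let $\gamma_f\subseteq E(\{v_f\})$ be the set of edges crossed by a dual path from $f$ to $f_{\{v_f\}}$, and put $\Gamma_f=\gamma_f\oplus\Gamma_{\{v_f\}}$.
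For an edge set $P$, define
\[
\chi(P,f)=|P\cap\Gamma_f| \bmod 2 .
\]
The set $\Gamma_f$ consists of the edges crossed an odd number of times by a dual walk from $f$ to $f_V$.
Thus a cycle $P$ separates $f$ from $f_V$ if and only if $\chi(P,f)=1$.
Moreover, $\chi$ is additive in $P$ modulo two.

A \emph{basic path} with \emph{home} $R$ is a path $\pi(u,v)$ with $u,v\in X_1(R)$.
By~\eqref{eq:pairs} there are $\Otild(n)$ basic paths.
By Lemma~\ref{lem:waypoints}, every shortest path is a concatenation of $O(\log n)$ of them.

\begin{lemma}\label{lem:side}
There is a structure of size $\Otild(n)$ that, given a basic path $P$, computes $\chi(P,f)$ for any face $f$, and decides whether $e\in P$ for any edge $e$, in $\Otild(1)$ time.
It also computes $\chi(\{e\},f)$ in $\Otild(1)$ time.
\end{lemma}

\begin{proof}
We store the sets $\gamma_C$ and $\gamma_f$, whose total size is $O(n\log n)$.
This gives $\chi(\{e\},f)$ by $O(\log n)$ membership tests.

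Let $P$ have home $R$.
Call a piece \emph{relevant} to $P$ if it is a child of $R$ or a sibling of an ancestor of $R$, including $R$ itself.
The $O(\log n)$ relevant pieces partition $V$.
For each relevant piece $C$, split the edges of $P$ into three parts:
\begin{itemize}[itemsep=0pt]
\item the subpath $P_C$ from the first to the last vertex of $P$ in $C$;
\item the set $A_C$ of the at most two edges just before and just after $P_C$;
\item the set $B_C$ of remaining edges, none of which is in $E(C)$.
\end{itemize}
If $P$ misses $C$, then $B_C=P$.
Otherwise the endpoints of $P_C$ lie in $\partial C$.
Indeed, each of them either has a neighbor on $P$ outside $C$, or is an endpoint of $P$; in the latter case $C$ is a child of $R$, and $C\cap X_1(R)=\partial C$.
So $P_C$ has no edges or is a basic path with home $C$.
We store a pointer to $P_C$, the set $A_C$, and the bit $|B_C\cap\Gamma_C|\bmod2$.

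Given $f$, let $C$ be the relevant piece containing $v_f$.
The sets $\Gamma_f$ and $\Gamma_C$ differ only within $E(C)$, so
\[
\chi(P,f)\equiv\chi(P_C,f)+\chi(A_C,f)+|B_C\cap\Gamma_C|\pmod 2 .
\]
We compute the first term recursively.
In each further step the home is replaced by its child containing $v_f$, so there are $O(\log n)$ steps.

Given $e$, perform the same descent towards an endpoint of $e$.
At every step $e\notin B_C$, so $e\in P$ if and only if $e$ appears in one of the sets $A_C$ encountered.
\end{proof}

\subsection{Zones and the Procedure \textsc{Cover}}

We now prove Theorem~\ref{thm:cover}.
The tree of zones defined below plays the role of the dual Voronoi diagram of~\cite{GMWW18}, viewed as a coarsening of the cotree as in~\cite{MP26}.

\paragraph{Zones.}
Call a face \emph{special} if it is incident to the edge from a marked vertex to its parent.
Let $S$ consist of the special faces and the branching nodes of the minimal subtree of $T^*$ that spans them.
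Then $|S|=O(|M|)$.
The diagonals incident to faces of $S$ are called \emph{walls}.
Cutting the polygon along the walls divides it into $O(|M|)$ \emph{zones}.
The zones and walls are the nodes and edges of a tree $\mathcal Z$ of degree at most three.

The vertices of a zone have at most three colors, which we store.
This is clear if the zone is a face of $S$.
Any other zone has at most two walls, since otherwise it would contain a branching node.
Its corners therefore lie on at most two walks in $T$.
The zone has no special face, so neither walk changes color.

\paragraph{Locating a face.}
The fundamental cycle of a wall $uv$ is the symmetric difference of $uv$ and the tree paths from the root to $u$ and to $v$.
We store it as a list of $O(h\log n)$ basic paths and edges, together with the side of the wall that contains $f_V$.
By Lemma~\ref{lem:side}, we can decide in $\Otild(h)$ time on which side of a wall a given face lies.
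A search in an edge centroid decomposition of $\mathcal Z$ then finds the zone of any face with $O(\log n)$ such tests.

\paragraph{Standard channels.}
Partition the edges of $\mathcal Z$ into heavy paths~\cite{ST83}, and call each dyadic interval of edges of a heavy path a \emph{standard path}.
There are $O(|M|)$ standard paths, of total length $O(|M|\log n)$.
Any path in $\mathcal Z$ can be partitioned into $O(\log^2n)$ standard paths in $\Otild(1)$ time.

A standard path with $p\ge2$ walls defines a standard channel, namely the path of $T^*$ that starts with its first wall and ends with its last wall.
Every diagonal of this channel is an edge of a face in one of the $p-1$ interior zones of the path.
So the endpoints of its diagonals have at most $3(p-1)$ colors.
This proves the bounds on the size and on the total number of colors.

\begin{algorithm}[h]
\caption{\textsc{Cover}$(Y)$}\label{alg:cover}
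\begin{algorithmic}[1]
\State Locate the zones of all faces incident to vertices of $Y$
\State Let $\mathcal Z_Y$ be the minimal subtree of $\mathcal Z$ that spans these zones
\State Declare these zones and the branching nodes of $\mathcal Z_Y$ to be \emph{key zones}
\State Cut $\mathcal Z_Y$ at the key zones into paths, and partition each path into standard paths
\State \emph{Report} the key zones and the two end zones of each of these standard paths
\State \Return the colors of the reported zones, and the channels of the standard paths with at least two walls
\end{algorithmic}
\end{algorithm}

\paragraph{The procedure.}
Consider Procedure~\ref{alg:cover}.
Degrees are bounded, so there are $O(|Y|)$ key zones.
The paths between them are found by lowest common ancestor queries, without traversing $\mathcal Z_Y$.
This gives the stated time and output size.
Property~(i) is immediate.

The body of a returned channel consists of the interior zones of its standard path and the subtrees of $\mathcal Z$ that hang from them.
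No interior zone is a key zone.
In particular, none is a branching node of $\mathcal Z_Y$, so the hanging subtrees are disjoint from $\mathcal Z_Y$.
Hence the body contains no face incident to $Y$, which proves~(ii).

For~(iii), let the diagonal $c$ lie on the path of $T^*$ between two faces incident to $Y$.
If $c$ is a wall, it belongs to one of the chosen standard paths.
Either the channel of that path is returned, or $c$ is its only wall and both zones incident to $c$ are reported.
If $c$ is not a wall, it lies inside a zone of $\mathcal Z_Y$.
Suppose that this zone is not reported.
Then it is an interior zone of a chosen standard path, it contains no face incident to $Y$, and exactly two of its walls belong to $\mathcal Z_Y$.
The path of $T^*$ through $c$ must cross both walls, so $c$ lies between them and belongs to the returned channel.
This completes the proof of Theorem~\ref{thm:cover}.

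\section{Locating the Divergence Vertex}\label{sec:core}

\begin{theorem}\label{thm:core}
Let $q\in M\subseteq V$.
Given the global structure of Lemma~\ref{lem:side}, there is a structure of size $|M|(\log n)^{O(k)}$ that answers the following query in $(k\log n)^{O(k)}$ time.
Given a vertex $t$ and a set $F$ of at most $k$ edges, it returns a subset of $M$.
If $\pi_F(q,t)$ exists and has divergence vertex $y$, then this subset contains the last vertex of $M$ on $\pi(q,y)$.
\end{theorem}

We first define the structure, which does not depend on $t$ or $F$.
We then give the query procedure and prove its correctness.

\subsection{Nested Diagrams}

A diagram is a marked tree together with a function $\lambda$ that estimates the distance from $q$ after the failures.

\begin{definition}
A \emph{diagram} of depth $j$ is a tuple $(T,M,K,\lambda)$, where $(T,M)$ is a marked tree of order $2j+1$ rooted at $q$, $K$ is a set of vertices, and $\lambda$ is a function on $V$.
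Writing $\ell_T(v)$ for the length of $T[q,v]$, we require:
\begin{enumerate}[label=(D\arabic*),itemsep=0pt]
\item $\ell_T(v)\le\lambda(v)\le\lambda(u)+d(u,v)$ for all vertices $u,v$.
\item If $b\notin K$ and $v$ is a descendant of $b$, then $T[b,v]=\pi(b,v)$ and $\lambda(v)=\lambda(b)+d(b,v)$.
\end{enumerate}
\end{definition}

The \emph{root diagram} has depth $0$.
Its tree is the shortest path tree of $q$, its marks are the given set $M$, and it has $K=\{q\}$ and $\lambda(v)=d(q,v)$.

\paragraph{Children.}
Let $(T,M,K,\lambda)$ be a diagram of depth $j<2k$, and fix an oriented standard channel of $(T,M)$.
Let $Z$ be the set of its directed diagonals $yz$ that satisfy
\begin{equation}\label{eq:filter}
\ell_T(y)+w(yz)\ge\lambda(z).
\end{equation}
We call $y$ the \emph{tail} of $yz$.
If $Z$ is nonempty, the oriented channel has a \emph{child} $(T',M',K',\lambda')$, defined as follows.
Set
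\[
\lambda'(v)=\min_{yz\in Z}\bigl(\ell_T(y)+w(yz)+d(z,v)\bigr).
\]
This function is computed by one run of Dijkstra's algorithm in $G$.
The run assigns to every vertex $v$ a \emph{predecessor edge}.
It is either an edge $yv\in Z$ with $\lambda'(v)=\ell_T(y)+w(yv)$, or an edge $uv$ with $\lambda'(v)=\lambda'(u)+w(uv)$.

Let $K'$ be the set of ancestors in $T$ of the tails of $Z$.
In $T'$, the vertices of $K'$ keep their parent edges from $T$, and every other vertex takes its predecessor edge as its parent edge.
Finally, $M'$ consists of $q$ and the colors of the tails of $Z$.

\begin{lemma}\label{lem:child}
The child is a diagram of depth $j+1$.
It satisfies $\lambda'\ge\lambda$ and $M'\subseteq M\cap K'$.
Every tail of $Z$ has the same path from the root and the same color in both diagrams.
\end{lemma}

\begin{proof}
Follow parent edges of $T'$ from a vertex outside $K'$.
Each step either moves to a tail of $Z$ or strictly decreases $\lambda'$.
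So we eventually reach $K'$, and from there we follow $T$ to $q$.
Thus $T'$ is a spanning tree, and $K'$ is closed under taking ancestors in $T'$.
The color of a tail is one of its ancestors and belongs to $M'\subseteq M$.
This gives the claims about $M'$ and the tails.

For $yz\in Z$, inequality~\eqref{eq:filter} and (D1) give
$\ell_T(y)+w(yz)+d(z,v)\ge\lambda(z)+d(z,v)\ge\lambda(v)$.
Hence $\lambda'\ge\lambda$.

The second inequality of (D1) holds for $\lambda'$ by the triangle inequality.
We prove the first by induction from the root.
On $K'$ we have $\ell_{T'}=\ell_T\le\lambda\le\lambda'$.
Let $v\notin K'$.
If its predecessor edge is of the first kind, then $\ell_{T'}(v)=\lambda'(v)$.
Otherwise $\ell_{T'}(v)=\ell_{T'}(u)+w(uv)\le\lambda'(u)+w(uv)=\lambda'(v)$.

For (D2), let $v$ be a descendant of $b\notin K'$.
The path $T'[b,v]$ avoids $K'$, so all its edges are predecessor edges of the second kind.
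Its length is therefore $\lambda'(v)-\lambda'(b)$, which is at most $d(b,v)$ by (D1).
So it is the shortest path, and equality holds.

Finally, a path from the root of $T'$ consists of a path from the root of $T$, followed by at most one edge leaving $K'$ and, by (D2), one shortest path.
So $T'$ has order $2j+3$.
\end{proof}

The structure of Theorem~\ref{thm:core} consists of the root diagram and all its descendants.
For each diagram we store only the representation of $(T,M)$ from Theorem~\ref{thm:cover} and pointers to the children.
The tree $T$, the set $K$ and the function $\lambda$ are discarded after the construction.

\subsection{The Procedure \textsc{Candidates}}

Given $t$ and $F$, let $Y$ consist of $t$ and the endpoints of the edges of $F$.
We call Procedure~\ref{alg:candidates} on the root diagram.

\begin{algorithm}[h]
\caption{\textsc{Candidates}$(\mathcal D,Y)$}\label{alg:candidates}
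\begin{algorithmic}[1]
\State Run \textsc{Cover}$(Y)$ on the marked tree of $\mathcal D$, and output the returned colors
\For{each returned channel and each of its two orientations}
\If{the oriented channel has a child $\mathcal D'$}
\State \textsc{Candidates}$(\mathcal D',Y)$
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

Assume that $Q=\pi_F(q,t)$ exists.
Let $x^*$ be the color of its divergence vertex in the root diagram.
We must show that $x^*$ is output.

For a diagram $(T,M,K,\lambda)$ of depth $j$, let $U$ be the vertex set of the component of $T-F$ that contains $q$, and let $y$ be the last vertex of $Q$ in $U$.
We call the diagram \emph{faithful} if:
\begin{enumerate}[label=(F\arabic*),itemsep=0pt]
\item $K\subseteq U$.
\item $T[q,y]=Q[q,y]$, and the color of $y$ is $x^*$.
\item $\lambda(v)\le d_F(q,v)$ for every vertex $v$ after $y$ on $Q$.
\item At least $j$ distinct endpoints $b$ of edges of $F$ satisfy $\lambda(b)\ge d_F(q,b)$.
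\end{enumerate}
In the root diagram $y$ is the divergence vertex, so the root diagram is faithful.

\begin{lemma}\label{lem:progress}
Let $\mathcal D$ be a faithful diagram on which \textsc{Cover}$(Y)$ does not return the color $x^*$.
Then $\mathcal D$ has depth less than $2k$, and some orientation of a returned channel has a faithful child.
\end{lemma}

\begin{proof}
By (F2) and Theorem~\ref{thm:cover}(i), $y\notin Y$.
In particular $y\ne t$.
Let $yz$ be the next edge of $Q$.
It has not failed and $z\notin U$, so it is not an edge of $T$.

\emph{Finding the channel.}
Call an edge \emph{mixed} if exactly one of its endpoints is in $U$.
Each triangle has zero or two mixed edges.
Start at the mixed diagonal $yz$ and walk through the polygon in either direction, always leaving a triangle by its other mixed edge.
Since $T^*$ is a tree, the walk ends at a mixed side of the polygon.
A mixed edge of $T$ belongs to $F$.
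Hence $yz$ separates two faces incident to $Y$, and by Theorem~\ref{thm:cover}(iii) it belongs to a returned channel.
Orient this channel from $y$ to $z$.

Let $C$ be the component of $T-F$ that contains $z$, and let $b$ be its topmost vertex.
The parent edge of $b$ has failed, so $b\in Y$.
By Theorem~\ref{thm:cover}(ii), the banks contain no vertex of $Y$.
Therefore neither the banks nor the diagonals of the channel contain a failed edge.
It follows that all the diagonals lead from $U$ to $C$, and that $z\ne b$.
By (F1), $b\notin K$, so (D2) applies to $b$ and every vertex of $C$.

\emph{The diagram underestimates the distance to $b$.}
The vertex $b$ is reachable from $z$ within $C$, so $\pi_F(q,b)$ exists.
This path followed by $T[b,z]$ is a walk from $q$ to $z$ in $G-F$.
It ends with an edge of $T$, whereas the unique shortest path $Q[q,z]$ ends with the diagonal $yz$.
So the walk is strictly longer.
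By (D2) and (F3),
\[
\lambda(b)+d(b,z)=\lambda(z)\le d_F(q,z)<d_F(q,b)+d(b,z).
\]
Thus $\lambda(b)<d_F(q,b)$.
The edges of $F$ have at most $2k$ endpoints, so (F4) implies that the depth of $\mathcal D$ is less than $2k$.

By (F2) and (F3), $\ell_T(y)+w(yz)=d_F(q,z)\ge\lambda(z)$.
Hence $yz\in Z$, and the oriented channel has a child $(T',M',K',\lambda')$.
Define $U'$ and $y'$ for the child as $U$ and $y$ were defined for $\mathcal D$.

\emph{The child does not underestimate the distance to $b$.}
Let $uv\in Z$.
Follow $T[q,u]$, then the edge $uv$, and then $T[b,v]$ backwards.
This walk avoids $F$, and by (D2) its length is $\ell_T(u)+w(uv)+d(v,b)$.
Minimizing over $Z$ gives $\lambda'(b)\ge d_F(q,b)$.
Since $\lambda'\ge\lambda$, every endpoint counted in (F4) for $\mathcal D$ is still counted for the child, and $b$ is counted in addition.
So the child satisfies (F4).

\emph{The remaining conditions.}
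All tails lie in $U$, so $K'\subseteq U$.
The vertices of $K'$ keep their paths from the root, so $K'\subseteq U'$, which is (F1).
In particular $y\in U'$, so $y'$ is $y$ or comes after $y$ on $Q$.
Every vertex $v$ after $y$ on $Q$ satisfies
\begin{equation}\label{eq:lower}
\lambda'(v)\le d_F(q,z)+d(z,v)\le d_F(q,v),
\end{equation}
which gives (F3).

If $y'=y$, then (F2) follows from Lemma~\ref{lem:child}.
Otherwise, (D1) and~\eqref{eq:lower} give $\ell_{T'}(y')\le d_F(q,y')$.
The path $T'[q,y']$ avoids $F$, so by uniqueness it equals $Q[q,y']$.
The vertices after $y$ on $Q$ lie outside $U$, and $M'\subseteq K'\subseteq U$, so none of them is marked.
Thus $y'$ has the same color as $y$ in the child, and this color is $x^*$ by Lemma~\ref{lem:child}.
\end{proof}

By Lemma~\ref{lem:progress}, the recursion visits faithful diagrams of increasing depth until $x^*$ is output.
This happens at depth $2k$ at the latest.

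\subsection{Size and Running Time Analysis}

By Theorem~\ref{thm:cover}, the children of a diagram with $p$ marks have $O(p\log n)$ marks in total.
So all diagrams together have $|M|\cdot O(\log n)^{2k}$ marks.
Each tree has order $O(k)$, so each diagram takes $O(k\log n)$ words per mark.
The total size is $|M|(\log n)^{O(k)}$.

Since $|Y|\le2k+1$, a call to \textsc{Candidates} takes $\Otild(k^2)$ time and makes $O(k\log^2n)$ recursive calls.
The recursion has depth at most $2k$, so the running time and the output size are $(k\log n)^{O(k)}$.
This completes the proof of Theorem~\ref{thm:core}.

\section{The Oracle}\label{sec:oracle}

We now prove Theorem~\ref{thm:main}.
Let $\delta=\lceil(\log n)/m\rceil$.
The $\delta$-decomposition has height $O(m)$, and $2^\delta\le2n^{1/m}$.

\subsection{Components and Queries}

The oracle consists of $G$ and the following components.
\begin{enumerate}[label=(\Alph*)]
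\item \textbf{Side structure.} The structure of Lemma~\ref{lem:side}.
\item \textbf{Shortcuts.} For every internal piece $R$ of the $\delta$-decomposition and all $q,x\in X_\delta(R)$, the distance $d(q,x)$ and a decomposition of $\pi(q,x)$ into $O(\log n)$ basic paths.
\item \textbf{Nested diagrams.} For every such $R$ and every $q\in X_\delta(R)$, the structure of Theorem~\ref{thm:core} with source $q$ and $M=X_\delta(R)$.
\end{enumerate}
By~\eqref{eq:pairs}, the total size is $n^{1+1/m}(\log n)^{O(k)}$.

Each basic path, shortcut and diagram is obtained by one run of Dijkstra's algorithm.
The data stored for a path or a wall is then found by scanning paths with $O(n)$ edges.
So the construction performs $\Otild(n)$ operations per stored word, and $n^{2+1/m}(\log n)^{O(k)}$ operations in total.

\paragraph{The query.}
Fix a query $(s,t,F)$.
We allow two kinds of \emph{moves} from a vertex $q$.
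\begin{enumerate}[itemsep=0pt]
\item Traverse an edge incident to $q$ that is not in $F$.
\item Choose a piece $R$ with $q\in X_\delta(R)$, and query the structure of $(R,q)$ in component (C) with $t$ and $F$. Choose a returned vertex $x$ for which $\pi(q,x)$ avoids $F$, and traverse $\pi(q,x)$.
\end{enumerate}
Components (A) and (B) give the length of $\pi(q,x)$ and decide in $\Otild(k)$ time whether it avoids $F$.
The query enumerates all sequences of at most $ckm$ moves from $s$, for a sufficiently large constant $c$.
It returns the smallest length of a sequence that ends at $t$, or $\infty$ if there is none.

A vertex belongs to $O(m)$ pieces of the $\delta$-decomposition.
Hence there are $(k\log n)^{O(k)}$ moves from each vertex, and the query takes $(k\log n)^{O(k^2m)}$ time.
Every sequence of moves is a walk in $G-F$, so the answer is at least $d_F(s,t)$.
The next lemma shows that it equals $d_F(s,t)$, and completes the proof of Theorem~\ref{thm:main}.

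\begin{lemma}
If $Q=\pi_F(s,t)$ exists, then some sequence of $O(km)$ moves traverses $Q$.
\end{lemma}

\begin{proof}
Let $Q[u,v]$ be a shortest path of $G$.
We claim that $O(m)$ moves along $Q$ lead from $u$ to $v$ or to a later vertex of $Q$.
Take the vertices $x_i$ and the pieces $R_i$ given by Lemma~\ref{lem:waypoints} for $Q[u,v]$, and suppose that we have reached $q=x_{i-1}$.

The path $\pi_F(q,t)$ is $Q[q,t]$, and its divergence vertex $y$ is $v$ or comes after $v$.
By Theorem~\ref{thm:core}, the structure of $(R_i,q)$ returns the last vertex $x$ of $X_\delta(R_i)$ on $Q[q,y]$.
The path $\pi(q,x)=Q[q,x]$ avoids $F$, so we may move to $x$.
Either $x$ comes after $v$, or $x=x_i$.
The claim follows by induction on $i$.

By Theorem~\ref{thm:restoration}, $Q$ consists of at most $2k+1$ parts, each a shortest path of $G$ or a single edge.
From any vertex of a part, we can reach or pass the end of that part, by the claim or by one move of the first kind.
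\end{proof}

\subsection{Graphs of Bounded Genus}

\begin{theorem}\label{thm:genus}
For every fixed $g$, Theorem~\ref{thm:main} holds for graphs given with a cellular embedding in the orientable surface of genus $g$.
\end{theorem}

\begin{proof}
The graph has $O(n)$ edges and is triangulated as before.
Lemma~\ref{lem:decomposition} holds with the separators of~\cite{GHT84}.
The proofs of Lemmas~\ref{lem:waypoints}, \ref{lem:side} and~\ref{lem:child} do not use planarity.

For a spanning tree $T$, choose a spanning tree $T^*$ of the dual that avoids the edges of $T$.
A set $\Lambda$ of $2g$ edges belongs to neither tree~\cite{Epp03}.
Gluing the faces along $T^*$ again gives a triangulated polygon, whose sides are now copies of the edges of $T\cup\Lambda$.
We make three changes.

First, consider the set of faces on one side of a wall $c$.
Its boundary modulo two has even degrees and is contained in $T\cup\Lambda\cup\{c\}$.
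It is therefore a symmetric difference of at most $2g+1$ fundamental cycles.
We store these cycles, and the value of $\chi$ on their sum gives the side of a face as before.

Second, we declare the faces incident to $\Lambda$ special.
Then every zone still has at most three colors.

Third, when running \textsc{Cover} on a tree, we add the endpoints of its set $\Lambda$ to $Y$.
The banks of the returned channels are then walks in $T-F$.
In the proof of Lemma~\ref{lem:progress}, the edge $yz$ is not in $\Lambda$ because $y\notin Y$.
The walks across mixed edges end at edges of $F\cup\Lambda$, whose faces are incident to $Y$.
The rest of the proof is unchanged.
\end{proof}

\end{document}
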